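\documentclass[11pt]{article}
\usepackage[scale=0.8]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{noitemsep,label={\rm(\alph*)}}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newenvironment{proofclaim}{\begin{proof}[Proof of claim]}{\end{proof}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Cut}{Cut}

\begin{document}
\title{An Ore-type Brooks theorem for equitable colouring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A proper colouring of a graph is \emph{equitable} if no colour class has two more vertices than another. Extending the Hajnal--Szemer\'edi theorem, Kierstead and Kostochka proved in 2008 that a graph has an equitable $k$-colouring if $d(x)+d(y)\le 2k-1$ for every edge~$xy$. They conjectured that, for $k\ge3$, the bound can be raised to $2k$ unless the graph contains $K_{k+1}$ or $K_{c,2k-c}$ for some odd~$c$.

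We prove this conjecture for every $k\ge 3$ and for graphs of every order. The Chen--Lih--Wu conjecture is a special case.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $k\in\mathbb N$ and let $G$ be a finite simple graph. In this paper, a \emph{$k$-colouring} of $G$ is a partition of $V(G)$ into $k$ independent sets, called \emph{colour classes}. It is \emph{equitable} if every class has size $\lfloor |V(G)|/k\rfloor$ or $\lceil |V(G)|/k\rceil$. Hajnal and Szemer\'edi~\cite{HS} showed that such a colouring exists whenever $\Delta(G)\le k-1$. Shorter proofs were found by Kierstead and Kostochka~\cite{KKshort} and recently by DeBiasio~\cite{D}. For ordinary colourings, Brooks' theorem~\cite{B} saves one colour: a connected graph $G$ with $\Delta(G)\le k$ is $k$-colourable unless $G=K_{k+1}$, or $k=2$ and $G$ is an odd cycle. The following equitable analogue strengthens an earlier conjecture of Meyer~\cite{M}.

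\begin{conj}[Chen, Lih, and Wu~\cite{CLW}]\label{conj:CLW}
A connected graph of maximum degree $\Delta$ has an equitable $\Delta$-colouring, unless it is complete, an odd cycle, or $K_{\Delta,\Delta}$ with $\Delta$ odd.
\end{conj}

We study a weaker degree condition, which allows vertices of degree up to $2k-1$. The \emph{Ore-degree} $\theta(G)$ is the maximum of $d(x)+d(y)$ over all edges $xy$ of $G$ (and is $0$ if $G$ has no edges). Kierstead and Kostochka~\cite{KKore} proved that $G$ has an equitable $k$-colouring if $\theta(G)\le 2k-1$. The graphs $K_{k+1}$ and $K_{c,2k-c}$ with $c$ odd have Ore-degree $2k$ and no equitable $k$-colouring. In the same paper it was conjectured that these are the only obstacles.

\begin{conj}[Kierstead and Kostochka~\cite{KKore}]\label{conj:KK}
Let $k\ge3$. If $\theta(G)\le 2k$ and $G$ has no equitable $k$-colouring, then $G$ contains $K_{k+1}$ or $K_{c,2k-c}$ for some odd~$c$.
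\end{conj}

Since $\theta(G)\le2\Delta(G)$, Conjecture~\ref{conj:KK} implies Conjecture~\ref{conj:CLW}. Write $n=|V(G)|$. Conjecture~\ref{conj:CLW} was proved for $\Delta\le 3$ by Chen, Lih, and Wu~\cite{CLW}, and for $\Delta=4$ and for $\Delta\ge n/4$ by Kierstead and Kostochka~\cite{KK4,KKref}. Conjecture~\ref{conj:KK} was proved for $k=3$ in~\cite{KKore}, for $n=3k$ by Kierstead, Kostochka, Molla, and Yeager~\cite{KKMY}, and for $k$ linear in $n$ with $n$ large by Cheng, Li, Sun, and Wang~\cite{CLSW}. See~\cite{KKX} for a survey. We prove Conjecture~\ref{conj:KK} with no restriction on $k$ or~$n$.

\begin{thm}\label{thm:main}
Let $k\ge3$ and let $G$ be a graph with $\theta(G)\le 2k$. If $G$ contains neither $K_{k+1}$ nor $K_{c,2k-c}$ for any odd $c$, then $G$ has an equitable $k$-colouring.
\end{thm}

Our starting point is an idea of Gao, Lo, and Shan~\cite{GLS}, who studied equitable partitions into forests and degenerate graphs. In each class $W$ they isolate a subset $W^*$ that is responsible for keeping other vertices out of~$W$, and they choose a colouring in which these subsets are smallest. They then count in two ways the edges between $W^*$ and the inaccessible classes. Their upper bound comes from showing that other accessible classes use up many of the edges at~$W^*$. For proper colourings their definition gives $W^*=W$. We replace it by the \emph{core} of a class, which is the set of vertices that remain in the class under every suitable recolouring, and carry out their strategy for the core.

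Accessible classes, terminal classes and solo neighbours come from~\cite{HS,KKshort,KKore}. As in the recent proofs of the equitable vertex arboricity conjecture~\cite{GS,NZ}, we often leave one vertex uncoloured. We remove unwanted components by repeated exchanges, in the manner of Catlin~\cite{C} and Rabern~\cite{R}. The only results that we use without proof are the theorems of Brooks and Hall.

\subsection{Structure of the paper}

In Section~\ref{sec:near} we fix a minimal counterexample and develop the basic recolouring operations. In Section~\ref{sec:core} we define cores, bound the number of edges at a core from below, and introduce the exchanges used for the upper bound. Section~\ref{sec:proof} compares the two bounds and proves Theorem~\ref{thm:main}.

\subsection{Notation}

For a vertex $v$ and a vertex set $S$, write $N(v,S)=N(v)\cap S$ and $d(v,S)=|N(v,S)|$. Degrees and neighbourhoods are taken in $G$ unless a subscript indicates otherwise. We abbreviate $S\cup\{v\}$ and $S\setminus\{v\}$ to $S+v$ and $S-v$, and we identify an induced subgraph with its vertex set. After permuting colours, equitable $k$-colourings of disjoint graphs combine into an equitable $k$-colouring of their disjoint union.

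\section{Properties of a near-equitable colouring}\label{sec:near}

For $j\in\mathbb N$, a \emph{$j$-obstruction} is $K_{j+1}$, or $K_{c,2j-c}$ with $c$ odd, or, when $j=2$, an odd cycle. For $j\ge2$, we call an obstruction of the second type a \emph{biclique}, and a \emph{star} if it is $K_{1,2j-1}$. Every edge of a $j$-obstruction has degree sum $2j$. Hence, in a graph of Ore-degree at most $2j$, every subgraph that is a $j$-obstruction is a component. For the induction we include the cases $k\le2$.

\begin{thm}\label{thm:all}
Let $k\in\mathbb N$. Every graph of Ore-degree at most $2k$ that contains no $k$-obstruction has an equitable $k$-colouring.
\end{thm}

If $k=1$ there are no edges, and if $k=2$ every component is a path or an even cycle. So these cases hold. Suppose that the theorem is false. Choose a counterexample $G$ with $k\ge3$ minimum and then with $m=\lceil |V(G)|/k\rceil$ minimum. Clearly $m\ge2$. Adding a disjoint clique on fewer than $k$ vertices leaves a counterexample, so we may assume that $|V(G)|=km$. Subject to this, let $G$ have the fewest edges. We fix $G$, $k$ and $m$ for the rest of the paper. A vertex is \emph{high} if its degree exceeds~$k$.

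A $k$-colouring of $G$ is \emph{near-equitable} if it has one class of size $m-1$, one of size $m+1$, and $k-2$ of size~$m$. The next proof follows the proof of Brooks' theorem by Melnikov and Vizing~\cite{MV}.

\begin{lem}\label{lem:near}
The graph $G$ has a near-equitable $k$-colouring.
\end{lem}

\begin{proof}
Suppose not. Let $p$ be a non-isolated vertex. Delete an edge at $p$, colour equitably by minimality, and uncolour $p$. This gives a colouring of $G-p$ with class sizes $m-1,m,\dots,m$. In every such colouring the uncoloured vertex has a neighbour in each class. So all non-isolated vertices have degree at least $k$, and hence exactly $k$. Thus the uncoloured vertex always has exactly one neighbour of each colour. A \emph{slide} gives the uncoloured vertex the colour of a neighbour and uncolours that neighbour. It preserves the class sizes.

Let $p_i$ be the neighbour of $p$ with colour $i$. Slides in colours $i$ and $j$ preserve the set formed by these two classes and the uncoloured vertex. In the subgraph induced on this set, every vertex of the component containing $p$ can become uncoloured, and so has degree two. This component is therefore a cycle $P_{ij}$, and sliding once around it interchanges $i$ and $j$ on $P_{ij}-p$. Moreover, every vertex of $P_{ij}$ has exactly one neighbour of each colour $\ell\notin\{i,j\}$. It follows that $P_{ij}$ and $P_{i\ell}$ meet only in $p$ and~$p_i$.

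Since $G$ has no $K_{k+1}$, we may assume that $p_1p_2\notin E(G)$. Let $u\ne p_2$ be the neighbour of $p_1$ with colour $2$ on $P_{12}$. Interchange $1$ and $3$ on $P_{13}-p$. The path $P_{12}-p-p_1$ keeps its colours, so $u$ lies on the new cycle $P_{12}$. As $p_1$ now has colour $3$, the vertex $u$ also lies on the new cycle $P_{23}$, a contradiction.
\end{proof}

Given disjoint independent sets, exactly one of which, $V_0$, has size $m-1$, let $\cD$ be the digraph on these sets in which $VW$ is an arc if $V\ne W$ and some vertex of $V$ has no neighbour in $W$. A set is \emph{accessible} if it has a directed path to $V_0$. Let $a$ be the largest number of accessible classes in a near-equitable $k$-colouring of $G$, and let $b=k-a$. The class of size $m+1$ is never accessible, since moving one vertex along each arc of a path to $V_0$ would make the colouring equitable. So $1\le b<k$, and Theorem~\ref{thm:all} holds with $b$ in place of~$k$.

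A \emph{prestate} is a family $\cA$ of $a$ disjoint independent sets, called \emph{classes}, such that one class $V_0$ has size $m-1$, the others have size $m$, and all are accessible. Classes carry labels, and keep their names when their vertices change. Let $A$ be the union of the classes and let $B=V(G)\setminus A$, so
\[
 |B|=bm+1 .
\]
A \emph{routing} assigns to each class $V\ne V_0$ a parent class, and a \emph{representative} in $V$ with no neighbour in the parent, so that following parents always leads to $V_0$. We say that the representative \emph{points to} the parent. To \emph{shift from $V$} is to move each representative on the path from $V$ to $V_0$ into the class to which it points. A class $W$ is \emph{terminal} if every other class has a path to $V_0$ that avoids $W$. This property does not depend on the vertices in~$W$.

A vertex $y\in B$ is \emph{removable} if $B-y$ has an equitable $b$-colouring. If $N(y,W)=\{z\}$ for a class $W$, then $z$ is a \emph{solo neighbour} of $y$. We call $y$ \emph{tight} if it has exactly one neighbour in each class.

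\begin{fact}\label{fact:shift}
In a prestate, a removable vertex $y$ has a neighbour in every class. No solo neighbour of $y$ is a representative in any routing.
\end{fact}

\begin{proof}
Otherwise shift from the class in question and insert $y$ into it. Together with an equitable $b$-colouring of $B-y$, this colours $G$ equitably.
\end{proof}

A \emph{state} is a prestate in which every vertex of $B$ has a neighbour in every class. In a state we have $\theta(G[B])\le 2k-2a=2b$. A \emph{bad component} is a $b$-obstruction in $G[B]$. A state is \emph{clean} if it has no bad component, and \emph{almost clean} if it has at most one.

\begin{fact}\label{fact:removable}
The following hold in every state.
\begin{enumerate}
\item Every vertex of a bad component is tight.
\item If $B-y$ contains no $b$-obstruction, then $y$ is removable.
\item If all bad components are bicliques, then all their vertices are removable.
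\item If one vertex of a bad component is removable, then all of its vertices are.
\end{enumerate}
\end{fact}

\begin{proof}
Part (a) follows from $\theta(G)\le 2a+2b$, and (b) from the minimality of~$k$.

For (c), a biclique has a $b$-colouring with class sizes $1,3,2,\dots,2$. Hence adding it to an equitably $b$-coloured graph whose order is not divisible by $b$ gives an equitably $b$-colourable graph: match the class of size $1$ with a larger class and the class of size $3$ with a smaller one. Let $y$ lie in a biclique $C$. The graph $C-y$ has order $2b-1$ and is equitably $b$-colourable by the minimality of $k$. Add the other bicliques one at a time, and then the rest of $B$, which contains no $b$-obstruction.

For (d), let $z$ be a removable vertex of a bad component $C$, and let $y\in C$. If $C$ is a clique or a cycle, then $B-y$ is isomorphic to $B-z$. If $C$ is a biclique, then so are all other bad components, as they are $b$-colourable. Now apply~(c).
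\end{proof}

Let $y$ be a removable vertex in a state, with a solo neighbour $z\in W$. To \emph{swap $y$ with $z$} is to replace $W$ by $W-z+y$. This swap in $W$ is \emph{legal} if, for some routing, $y$ is adjacent to no representative that points to $W$. The swap is legal whenever $W$ is terminal, since there is then a routing in which nothing points to $W$. If $y$ is tight, then the swap is legal for every routing, by Fact~\ref{fact:shift}. The treatment of high vertices in the next lemma extends an argument of Kierstead and Kostochka; see~\cite{KKore} and~\cite[Section~2]{KKX}.

\begin{lem}\label{lem:swap}
A legal swap of $y$ with $z\in W$ produces a state in which $z$ is removable and the same routing remains valid. In particular, $z$ has a neighbour in every class other than $W$, and every other vertex of $B$ with solo neighbour $z$ is adjacent to~$y$.
\end{lem}

\begin{proof}
By Fact~\ref{fact:shift}, $z$ is not a representative. So the routing survives, and we obtain a prestate in which $z$ is removable. By Fact~\ref{fact:shift} again, $z$ has a neighbour in each of its classes. Suppose for a contradiction that some $y'\in B-y$ has no neighbour in $W'=W-z+y$. Then $y'z\in E(G)$.

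Colour $B-y$ with $b$ \emph{outer} classes of size $m$. We now have $k$ classes and one uncoloured vertex $z$. It suffices to reach a position in which the routing is valid, $W'$ is unchanged, $y'$ is in an outer class or uncoloured, and the uncoloured vertex has no neighbour in some class $Q$. Indeed, if $Q\in\cA$, we insert the vertex and shift from $Q$ to colour $G$ equitably. If $Q$ is outer, inserting the vertex gives a near-equitable colouring in which the class of $y'$ and all classes of $\cA$ are accessible, contrary to the definition of~$a$.

So assume that $z$ has a neighbour in all $k$ classes. If $z$ is not high, then it has exactly one in each. Let $z$ replace $y'$, and take $Q=W'$. If $z$ is high and has exactly one neighbour $q$ in some outer class, let $z$ replace $q$. As $d(q)<k$, a suitable $Q$ exists.

It remains to consider the case that $z$ has at least two neighbours in every outer class. As $d(y')\ge a$, we have $d(z)\le a+2b$. Hence $z$ is tight and $d(z)=2k-a$. Since $G$ contains no $K_{1,2k-1}$, we have $a\ge2$. Let $z$ replace its neighbour $q$ in a class of $\cA$ other than $W'$. By Fact~\ref{fact:shift}, $z$ is adjacent to no representative, so the routing survives. As $d(q)\le a<k$, a suitable $Q$ exists.
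\end{proof}

We will often use the following consequence of Fact~\ref{fact:removable}(b).
\begin{equation}\label{eq:next}
\parbox{0.86\textwidth}{If $B-y$ contains no $b$-obstruction, then after a legal swap of $y$ with $z$ any bad component contains $z$. So the new state is almost clean, and deleting any neighbour of $z$ from the new set $B$ leaves no $b$-obstruction.}
\end{equation}

For a class $X$, let $H_X=G[B\cup X]$. This graph is unchanged by swaps in $X$. A \emph{trap} of $H_X$ is a component that is $K_{b+2}$ or, when $b=1$, an odd cycle. Every trap contains a bad component $K_{b+1}$, so a clean state has no traps. The next lemma shows that, in the absence of traps, a bad component can be destroyed by swaps in~$X$.

\begin{lem}\label{lem:clean}
Let $\sigma$ be a state, $X$ a class such that $H_X$ has no trap, and $v\in B$. Let $C_0$ be a bad component whose vertices are removable. Then there is a sequence of legal swaps in $X$ after which every bad component is a bad component of $\sigma$ other than $C_0$. Each vertex that enters $X$ is tight at that time, is not high, and is not~$v$.
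\end{lem}

\begin{proof}
At step $i\ge1$ we swap a vertex $y_i\in C_{i-1}$ with its solo neighbour $z_i\in X$. If $z_i$ then lies in a bad component, we call it $C_i$ and continue. Otherwise we stop. These swaps are legal by Fact~\ref{fact:removable} and Lemma~\ref{lem:swap}. A bad component that avoids $z_i$ was present before step $i$ and avoids $y_i$. So the final state is as required.

We may assume that $v\in C_0$. If not, protect an arbitrary vertex of $C_0$ instead, and start afresh from $C_i$ if some $C_i$ contains $v$. Call a vertex of $C_i$ \emph{eligible} if it is neither high nor $v$, it belongs to the initial set $B$, and its current solo neighbour in $X$ belongs to the initial set $X$. If we use only eligible vertices, then no $y_i$ ever leaves $X$ and the $z_i$ are distinct, so the process stops. We show that the choices can be made so that an eligible vertex is always available.

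\smallskip\noindent\textbf{Case 1: $b=1$.}
We take $C_0=\{v,y_1\}$ and $C_i=\{z_i,y_{i+1}\}$. These vertices have degree $k$ in $G$ and degree two in $H_X$. So $v,y_1,z_1,y_2,\dots$ is a path, and each choice is eligible, unless the sequence returns to $v$. As $v$ stays in $B$, it could only return as some $y_{i+1}$. This would give an odd cycle that is a trap.

\smallskip\noindent\textbf{Case 2: $b\ge2$.}
Call $C_i$ \emph{new} if it is disjoint from $C_0,\dots,C_{i-1}$. The neighbours of $y_\ell$ in $H_X$ lie in $C_{\ell-1}+z_\ell$. So in a new component $C_i$ every vertex that is not high is eligible, except $z_i$ (or $v$, if $i=0$). Every bad component has at least three vertices that are not high, so $C_i$ has at least two eligible vertices.

If the new component $C_i$ is a star, choose any eligible leaf as $y_{i+1}$. Otherwise choose an eligible $y_{i+1}$ whose neighbours in $C_i$ do not all have the same solo neighbour in $X$. This is possible. Indeed, if $C_i$ is not a clique, then each of its vertices has two non-adjacent neighbours in $C_i$, and these have distinct solo neighbours by Lemma~\ref{lem:swap}. If $C_i$ is a clique and two choices fail, then all vertices of $C_i$ have the same solo neighbour $x\in X$. Now $d(x)\le k$, and $x$ has a neighbour in each of the other $a-1$ classes by Lemma~\ref{lem:swap}. So $C_i+x$ is a trap, a contradiction.

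In all cases $R=C_i-y_{i+1}$ is connected. Suppose that a later component meets $R$, and let $C_j$ be the first one. Then $R\subseteq C_j$. Each neighbour $q\in R$ of $y_{i+1}$ is tight again, so its former solo neighbour has left $X$ as some $z_\ell$ with $i<\ell\le j$. Then $q\in C_\ell$, so $\ell=j$. By the choice of $y_{i+1}$, the component $C_i$ is a star. Its centre has degree $a+2b-1$, so $C_j$ is the star $R+z_j$. A second eligible leaf of $C_i$ is still eligible in $C_j$, and we choose it as $y_{j+1}$. From then on the centre has two neighbours $y_{i+1},y_{j+1}$ in $X$, so no later bad component meets the connected graph $C_j-y_{j+1}$.

Thus each component that we encounter is new or is the second visit to a star. In both cases we can continue.
\end{proof}

A near-equitable colouring with $a$ accessible classes gives a state in which $B$ is $b$-colourable. In this state there are no traps and all bad components are bicliques. By Fact~\ref{fact:removable}(c) and repeated use of Lemma~\ref{lem:clean} in one class, \emph{a clean state exists}.

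\section{The core of a colour class}\label{sec:core}

Let $X$ be a terminal class in a clean state. Two states are \emph{$X$-equivalent} if they agree on all classes other than $X$. The \emph{core} $X^*$ is the set of vertices that belong to the class $X$ in every clean $X$-equivalent state. A vertex of $X\setminus X^*$ lies in $B$ in one of these states. Hence
\begin{equation}\label{eq:frozen}
\text{every vertex of $X\setminus X^*$ has a neighbour in every class other than $X$.}
\end{equation}
As $H_X$ has no trap, Fact~\ref{fact:removable}(b) and Lemma~\ref{lem:clean} show that
\begin{equation}\label{eq:core}
\text{the class $X$ contains $X^*$ in every almost clean $X$-equivalent state.}
\end{equation}

Part (b) of the next lemma is our lower bound on the number of edges between $B$ and~$X^*$.

\begin{lem}\label{lem:count}
Let $X$ be a terminal class in a clean state.
\begin{enumerate}
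\item Every vertex of $B$ with a neighbour in $X^*$ has at least two neighbours in $X$.
\item If $X$ has the fewest high vertices among all clean $X$-equivalent states, then
\[
|B|\le b\,|X\setminus X^*|+\frac12\sum_{y\in B}\min\{2,d(y,X^*)\}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
A swap with a solo neighbour in $X^*$ would contradict \eqref{eq:next} and \eqref{eq:core}. This proves~(a).

For (b), let $P$ consist of $X^*$ and the high vertices of $X$, and let $L=X\setminus P$. No $y\in B$ has a high solo neighbour in $X$. Indeed, such a vertex $y$ is not high, so swapping and then applying Lemma~\ref{lem:clean} if necessary would reduce the number of high vertices in $X$. Thus every neighbour in $B$ of a vertex of $P$ has at least two neighbours in $X$, and has degree at least $a+1$. With \eqref{eq:frozen} this gives
\[
d(x,B)\le 2b\quad\text{for }x\in P\setminus X^*,\qquad\text{and}\qquad d(x,B)\le b+1\quad\text{for }x\in L .
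\]
Let $f(y)=1-\frac12\min\{2,d(y,P)\}$. By the first bound, it suffices to prove that $\sum_{y\in B}f(y)\le b|L|$.

If $y$ has no neighbour in $L$, then $f(y)=0$. Call $x\in L$ \emph{full} if $d(x,B)=b+1$, and \emph{thin} otherwise. The neighbours of thin vertices contribute at most $b$ for each thin vertex. Consider the bipartite graph formed by the edges between the full vertices and $B$. Let $K$ be a component of it with $\tau\ge1$ full vertices. It remains to show that the vertices of $K\cap B$ with no thin neighbour contribute at most~$b\tau$.

Suppose not. Since $K$ has $(b+1)\tau$ edges, we have $|K\cap B|\le b\tau+1$. So equality holds, $K$ is a tree, no vertex of $K\cap B$ has a thin neighbour, and at most one edge joins $K\cap B$ to $P$. Full vertices have degree $k$, so no vertex of $K$ is high, and $G[V(K)]$ has maximum degree at most $b+1$. Since $B$ contains no $K_{b+1}$, Brooks' theorem shows that $G[V(K)]$ is $(b+1)$-colourable. It has $(b+1)\tau+1$ vertices, so it has an independent set $J$ of size $\tau+1$.

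We have $|N_K(J\cap B)|\le\tau-|J\cap X|<|J\cap B|$. Let $I\subseteq J\cap B$ be minimal with $|N_K(I)|<|I|$. Then $|N_K(I)|=|I|-1$, and every vertex of $N_K(I)$ has at least two neighbours in $I$. As $K$ is a tree, counting edges shows that $I\cup N_K(I)$ induces a tree in which every vertex of $N_K(I)$ has degree exactly two. If $I$ has a neighbour $x^*\in P$, add $x^*$ to this tree as a leaf. The resulting tree $\Gamma$ contains all edges between $I$ and~$X$.

Repeatedly swap a leaf $y\in I$ of $\Gamma$ with its neighbour $x$, and delete both from $\Gamma$. If $x\ne x^*$, let $y^+$ be the other neighbour of $x$ in $\Gamma$. What remains is again a tree, and it contains all edges between its vertices in $I$ and the current class $X$. If the new state is clean, continue with any leaf in $I$. Otherwise, by \eqref{eq:next}, $y^+$ lies in the unique bad component. Then $y^+$ is tight, so it is a leaf, and we continue with it. All these swaps are legal because $X$ is terminal.

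If $x^*$ does not exist, we end with a vertex of $I$ in $B$ that has no neighbour in $X$, contrary to Lemma~\ref{lem:swap}. Otherwise we end with an almost clean state in which $x^*\in B$. By \eqref{eq:core} we have $x^*\notin X^*$, so $x^*$ is high. No high vertex has entered $X$. Applying Lemma~\ref{lem:clean} if necessary, we obtain a clean $X$-equivalent state with fewer high vertices in $X$, a contradiction.
\end{proof}

Suppose that $a=1$. Then $X=V_0$ is terminal. By Lemma~\ref{lem:count}(a), each vertex of $X^*$ has degree at most $2k-2=2b$. For a suitable clean state, Lemma~\ref{lem:count}(b) gives $bm+1\le b(m-1)$, which is false. Hence $a\ge2$.

For the upper bound, we would like to swap a neighbour of $X^*$ into another class $W$ and then restore cleanliness by Lemma~\ref{lem:clean}. This fails if the swap creates a trap, in which case we keep swapping in~$W$.

Fix a clean state, distinct classes $X$ and $W$, and a vertex $y_1\in B$ with $d(y_1,X)\ge2$ that has a legal swap with some $z_1\in W$. Perform this swap. Suppose that we have just swapped $y_i$ with $z_i$ in $W$. If the current graph $H_X$ has no trap, stop and set $r=i$. Otherwise let $K_i$ be a trap. By \eqref{eq:next}, it contains the unique bad component $C_i$, which is a copy of $K_{b+1}$ containing $z_i$. Choose $y_{i+1}\in C_i-z_i$ not adjacent to $y_1$, and swap it with its solo neighbour $z_{i+1}$ in $W$. This is legal, as $y_{i+1}$ is tight and removable. We call the sequence a \emph{chain} from $y_1$ in $W$, and $z_r$ its \emph{end}. Applying Lemma~\ref{lem:clean} in $X$ if necessary, we then obtain a clean state, which we call the \emph{outcome} of the chain.

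\begin{lem}\label{lem:chain}
A chain is well defined and finite. With $B$, $W$ and $H_X$ taken in the initial state, it has the following properties.
\begin{enumerate}
\item The vertices $y_1,\dots,y_r$ form an independent set in $B$, and $z_1,\dots,z_r$ are distinct vertices of $W$. For $1\le i<r$, we have $N(y_{i+1},W)=\{z_i,z_{i+1}\}$ and $N(y_{i+1},B)\subseteq C_i$.
\item The traps $K_1,\dots,K_{r-1}$ are disjoint, and each $K_i-z_i$ is a component of $H_X-y_1$.
\item If chains in $W$ from distinct vertices $y_1$ and $y_1'$ use a common vertex of $W$, then $y_1y_1'\in E(G)$.
\end{enumerate}
\end{lem}

\begin{proof}
Proof of (a): We use induction along the chain. The vertices of $C_i-z_i$ are adjacent to $z_i\in W$, so they lie in the initial set $B$. They are not all adjacent to $y_1$, as $B$ contains no $K_{b+1}$. So $y_{i+1}$ exists. If $y_{i+1}$ were adjacent to $y_\ell$ with $2\le\ell\le i$, then it would lie in $C_{\ell-1}$ and be adjacent to $z_{\ell-1}$. But $y_{i+1}$ is adjacent to no $z_j$ with $j<i$, since otherwise the clique $C_i$ would contain two vertices of $W$. Hence $z_{i+1}$ is a vertex of the initial class $W$ that has not been used, and (a) follows. In particular, the chain is finite.

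Proof of (b): Suppose that the statement holds for $K_1,\dots,K_{i-1}$. For $\ell<i$, the graph $K_\ell-y_{\ell+1}$ is connected and contains $z_\ell$. After step $i$, the vertex $z_\ell$ has only $b$ neighbours in the current set $B\cup X$, whereas traps are $(b+1)$-regular. So $K_i$ is disjoint from $K_\ell$. The neighbours of $y_{\ell+1}$ in $H_X-y_1$ lie in $K_\ell$. Therefore the connected graph $K_i-z_i$ is a component of $H_X-y_1$.

Proof of (c): Suppose that $y_1y_1'\notin E(G)$, and use primes for the second chain. Take the least $p$ such that $z_p=z_q'$ for some $q$. For $2\le\ell\le p$, the vertex $y_\ell$ and all its neighbours in $B$ are adjacent to $z_{\ell-1}$, which is not on the second chain. By (a), $y_\ell$ is neither equal nor adjacent to any $y_j'$. For $j\ge2$, the vertex $y_j'$ and all its neighbours in $B$ have exactly one neighbour in $X$, so none of them is $y_1$. Thus $y_1,\dots,y_p,y_1',\dots,y_q'$ are distinct and independent.

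Perform the first $p$ swaps of the first chain. If $q\ge2$, then $y_q'$ is now tight, with solo neighbour $z_{q-1}'$ in $W$. It is removable by \eqref{eq:next}, so we may swap it with $z_{q-1}'$. Continue backwards along the second chain. We reach a state in which $y_1'$ has no neighbour in $W$, a contradiction.
\end{proof}

\section{Equitable colourings under the Ore condition}\label{sec:proof}

We first select a family $\cT$ of terminal classes with a single exit $U$. This refines the choice made in~\cite{GLS}. For a class $U$ in a state, let $\Cut(U)$ be the set of classes other than $U$ all of whose paths to $V_0$ contain $U$. Since $a\ge2$, the set $\Cut(V_0)$ is non-empty. Consider all triples consisting of a clean state, a class $U$, and a non-empty set $\cT\subseteq\Cut(U)$ with no arc from $\cT$ to
\[
\cO=\cA\setminus(\cT\cup\{U\}).
\]
Any non-empty set $\Cut(U)$ can serve as $\cT$. Fix a triple for which $(|\Cut(U)|,|\cT|)$ is lexicographically smallest. Let $t=|\cT|$, and let $O$ be the union of the classes in~$\cO$.

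Let $\cS$ be the set of clean states that agree with the chosen state on every class in $\cO$ and have no arc from $\cT$ to $\cO$. Vertices of $B$ have neighbours in all classes. So a clean state belongs to $\cS$ if it arises from a member of $\cS$ by legal swaps in classes of $\cT\cup\{U\}$, or if it is $X$-equivalent to a member of $\cS$ for some $X\in\cT$. A \emph{gate} is a vertex in a class of $\cT$ that has no neighbour in $U$. Every state in $\cS$ has a gate.

\begin{fact}\label{fact:T}
The following hold in every state of $\cS$.
\begin{enumerate}
\item Every class in $\cT$ is terminal, and $\cD[\cT]$ is strongly connected.
\item If $y\in B$ has exactly one neighbour in each class outside $\cT$ and is not adjacent to some gate $g$, then the swap of $y$ in $U$ is legal.
\end{enumerate}
\end{fact}

\begin{proof}
The set $\Cut(U)$ is the same in all states of $\cS$. Indeed, the classes outside $\Cut(U)\cup\{U\}$ reach $V_0$ within $\cO$, and every arc leaving $\Cut(U)$ still ends at $U$. For $W\in\Cut(U)$ we have $\Cut(W)\subseteq\Cut(U)\setminus\{W\}$, so $\Cut(W)=\emptyset$ by minimality. A strong component of $\cD[\cT]$ with no arc to the rest of $\cT$ could replace $\cT$, so it equals $\cT$. This proves~(a).

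For (b), take any routing. Its path from $U$ to $V_0$ avoids $\cT$. By (a), we may change it on $\cT$ so that $g$ points to $U$ and all other representatives in $\cT$ point to classes of $\cT$. By Fact~\ref{fact:shift}, $y$ is adjacent to no representative outside~$\cT$.
\end{proof}

We now outline the main count. Choose $X\in\cT$ and a state in which $X^*$ is smallest and, subject to this, has the least weight of edges to $B$. If $y\in B$ has a neighbour in $X^*$, then the end of any chain from $y$ must send at least as much weight to $X^*$ as $y$ does. So either many edges at $X^*$ go to other classes, or $y$ has few solo neighbours. In the second case $y$ has large degree, and the Ore condition limits the degrees of its neighbours in $X^*$. The resulting upper bound matches Lemma~\ref{lem:count}(b), and equality forces the following structure.

\begin{lem}\label{lem:key}~
\begin{enumerate}
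\item Let $X\in\cT$. There are a state $\sigma\in\cS$, a set $Y\subseteq B$ of size $2b+1$, and distinct $x,x'\in X$ with $N(x)\setminus O=N(x')\setminus O=Y$. Moreover, each vertex of $Y$ has exactly two neighbours in each class of $\cT$, exactly one in each other class, and none in $B$.
\item Suppose that $\cO=\emptyset$. Let $\sigma$ and $Y$ be as in {\rm(a)}, and let $Z=\{z\colon N(z)=Y\}$. In the state $\sigma$, every class of $\cT$ that contains a vertex of $Z$ contains two.
\end{enumerate}
\end{lem}

\begin{proof}
We prove both parts together. For (a), let $\cS'=\cS$. For (b), let $X$ denote a class of $\cT$ that contains a vertex of $Z$. Note that $Z\subseteq A$ in $\sigma$. Let $\cS'$ consist of the states in $\cS$ in which $Y\subseteq B$ and each vertex of $Z$ is in the same class as in $\sigma$. In these states the vertices of $Z$ have no neighbours in $A$. So $Z\cap X\subseteq X^*$ by \eqref{eq:frozen}, and every vertex of $Y$ has a neighbour in $X^*$. In both parts, it follows that $\cS'$ contains every clean state that is $X$-equivalent to one of its members.

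Let $D(x)=|N(x)\setminus O|$. In a state of $\cS'$, define the \emph{weight} of a vertex $v\notin O$ by
\[
w(v)=\sum_{x\in N(v,X^*)}\frac1{D(x)},\qquad\text{so that}\qquad \sum_{v\notin O}w(v)\le|X^*| .
\]
Choose a state in $\cS'$ that minimises first $|X^*|$, then $\sum_{y\in B}w(y)$, and then the number of high vertices in $X$. The first two quantities are the same in all clean $X$-equivalent states, so Lemma~\ref{lem:count}(b) applies. As $|X|=m$, it gives
\begin{equation}\label{eq:lower}
\frac1{2b}\sum_{y\in B}\min\{2,d(y,X^*)\}\ge|X^*|+\frac1b .
\end{equation}
A vertex $x$ in a class of $\cT$ has a neighbour in each of the $a-t-1$ classes of $\cO$. Hence, for each neighbour $y$ of~$x$,
\begin{equation}\label{eq:D}
D(x)\le 2k-d(y)-(a-t-1)=2b+1+\bigl(a+t-d(y)\bigr).
\end{equation}

For (a), fix a gate $g$. Let $Y$ be the set of neighbours of $g$ in $B$ that have degree $a+t$ and at least two neighbours in every class of $\cT$. These vertices have the neighbourhood counts stated in (a). For (b), let $g\in Z\cap X$; this is a gate with $N(g)=Y$. In both parts, the vertices of $Y$ have degree $a+t$ and are adjacent to $g$. So $|Y|\le2b+1$ by~\eqref{eq:D}.

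A \emph{source} is a vertex of $B\setminus Y$ with a neighbour in $X^*$. It has at least two neighbours in $X$ by Lemma~\ref{lem:count}(a). A class $W$ is \emph{usable} for a source $y$ if either $W\in\cT$ and $d(y,W)=1$, or $W=U$ and $y,g$ satisfy the hypothesis of Fact~\ref{fact:T}(b). By Fact~\ref{fact:T}, the swap of $y$ in a usable class is legal. For each source and each class usable for it, fix one chain.

\begin{claim}\label{claim:transfer}
If $z_r$ is the end of a chain from a source $y_1$ in a usable class $W$, then $w(z_r)\ge w(y_1)$.
\end{claim}

\begin{proofclaim}
The outcome $\rho$ of the chain belongs to $\cS'$. To see this in part (b), note that $y_2,\dots,y_r$ have only one neighbour in $X$, so they are not in $Y$ by Lemma~\ref{lem:count}(a). While $Y\subseteq B$, no legal swap moves a vertex of $Z$, by Lemma~\ref{lem:swap}. No vertex of $Y$ can enter $X$ while $g\in X$.

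Let $K=K_1\cup\dots\cup K_{r-1}$. We show that the core of $X$ in $\rho$ is a subset of $X^*\setminus K$. The state at the end of the chain is almost clean and $X$-equivalent to $\rho$, so this core is a subset of $X$ by \eqref{eq:core}. Let $v\in X\setminus(X^*\setminus K)$. By \eqref{eq:core} again, it suffices to find an almost clean state that is $X$-equivalent to $\rho$ and has $v\in B$.

First suppose that $v\in K_i$. Interrupt the chain after step $i$. If $K_i$ is a clique, swap $z_i$ with $v$ in $X$. Otherwise $b=1$ and $K_i$ is an odd cycle. Its only edge inside $B$ is $y_{i+1}z_i$, so we can list its vertices in order as $y_{i+1},u_1,x_1,\dots,u_s,x_s$, where $u_1=z_i$, each $u_j\in B$ and each $x_j\in X$. Swap $u_j$ with $x_j$ for $j=1,\dots,s$ in turn. In both cases every swap is made at a vertex of the unique bad component, and so is legal. Afterwards $v\in B$, and $y_{i+1}$ lies in the unique bad component. The later cliques $C_j$ are untouched by Lemma~\ref{lem:chain}(b). So we can perform the remaining swaps of the chain, which gives the required state.

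Now suppose that $v\notin K$, so $v\notin X^*$. Take a clean $X$-equivalent state whose class $X_v$ omits $v$, and let
\[
X'=(X_v\setminus K)\cup(X\cap K).
\]
Neither $X$ nor $X_v$ contains $y_1$, which has a neighbour in $X^*$. Each component $K_i-z_i$ of $H_X-y_1$ is $K_{b+1}$ or, when $b=1$, a path of even order. Both $X$ and $X_v$ contain exactly one vertex of such a clique and exactly half of such a path. Hence $X'$ is an independent set of size $m$. It contains $X^*$, and it contains a neighbour of every other vertex of $H_X$. By \eqref{eq:frozen}, it retains every vertex that gives an arc out of $X$. As $X$ is terminal, replacing $X$ by $X'$ therefore gives a state~$\sigma'$.

Any bad component of $\sigma'$ contains $y_1$. If there were one, then $y_1$ would be removable and tight, with a solo neighbour in $X^*$. Swapping these two vertices would contradict \eqref{eq:next} and \eqref{eq:core}. So $\sigma'$ is clean and belongs to $\cS$. The vertex $g$ is still a gate, since $g\in X$ implies $g\in X^*$ by \eqref{eq:frozen}. By Fact~\ref{fact:T}, the swap of $y_1$ with $z_1$ is legal in $\sigma'$. Since $X'\cap K=X\cap K$, the same cliques $C_1,\dots,C_{r-1}$ appear in turn as bad components, and we can perform all swaps of the chain. This gives the required state.

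By the minimality of $|X^*|$, the core of $X$ in $\rho$ equals $X^*$, and $X^*\cap K=\emptyset$. For $i<r$, all neighbours of $z_i$ and $y_{i+1}$ in $X$ lie in $K_i$, so these vertices have weight zero. Swaps in $X$ do not change the total weight of $B$. This total therefore changes by $w(z_r)-w(y_1)$, which is non-negative by minimality.
\end{proofclaim}

Let $e(y)$ be the number of classes usable for a source $y$. By Lemma~\ref{lem:chain}(c), the sources whose chains end at a given vertex form a clique in $B$, so there are at most $b$ of them. Put $e(y)=0$ for all other $y\in B$. Then Claim~\ref{claim:transfer} yields
\begin{equation}\label{eq:upper}
|X^*|\ge\sum_{y\in B}w(y)+\sum_{z\in A\setminus O}w(z)\ge\sum_{y\in B}\Bigl(1+\frac{e(y)}b\Bigr)w(y).
\end{equation}

Consider a source $y$ and a vertex $x\in N(y,X^*)$. Let $u$ be the number of classes of $\cT$ that contain exactly one neighbour of $y$. Then $d(y)\ge a+t-u$, so $D(x)\le2b+1+u$ by \eqref{eq:D}. We distinguish two cases.
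\begin{itemize}[noitemsep]
\item Suppose that $yg\notin E(G)$. Either $U$ is usable and $e(y)=u+1$, or $y$ has two neighbours in a class outside $\cT$, so that $d(y)>a+t-u$ and $e(y)=u$. In both cases $D(x)\le2b+e(y)$.
\item Suppose that $yg\in E(G)$, which happens only in part (a). Then $e(y)=u$. If $u\ge1$, then $D(x)\le2b+2u$. If $u=0$, then $d(y)>a+t$ as $y\notin Y$, and so $D(x)\le2b$.
\end{itemize}
In all cases $D(x)\le2b+2e(y)$. Hence
\begin{equation}\label{eq:source}
\Bigl(1+\frac{e(y)}b\Bigr)w(y)\ge\frac{d(y,X^*)}{2b}\qquad\text{for every }y\in B\setminus Y .
\end{equation}
For $y\in Y$, \eqref{eq:D} shows that $D(x)\le2b+1$ for each $x\in N(y,X^*)$. So
\begin{equation}\label{eq:Y}
w(y)\ge\frac{\min\{2,d(y,X^*)\}}{2b}-\frac1{b(2b+1)} .
\end{equation}
Equality holds here only if $y$ has exactly two neighbours in $X^*$, both with $D(x)=2b+1$. Combining \eqref{eq:lower} and \eqref{eq:upper}--\eqref{eq:Y}, we obtain
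\[
|X^*|\ge|X^*|+\frac1b-\frac{|Y|}{b(2b+1)}\ge|X^*| .
\]
So $|Y|=2b+1$, and equality holds throughout \eqref{eq:upper}--\eqref{eq:Y}.

As $D(g)\le2b+1$, no source is adjacent to $g$. Thus $D(x)\le 2b+e(y)$ for every source $y$ and every $x\in N(y,X^*)$, and equality in \eqref{eq:source} forces $e(y)=0$ and $D(x)=2b$. Equality in \eqref{eq:upper} now shows that no vertex of $A\setminus O$ has a neighbour in $X^*$. Let $x,x'$ be the two neighbours in $X^*$ of some vertex of $Y$. Since $D(x)=D(x')=2b+1$, they are adjacent to no source. Therefore $N(x)\setminus O=N(x')\setminus O=Y$. This proves (a). In part (b) it shows that $x,x'\in Z$, and so both lie in the class $X$ in $\sigma$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Fix $X\in\cT$, and let $\sigma$, $Y$, $x$ and $x'$ be as in Lemma~\ref{lem:key}(a). We show that $G$ has an equitable $k$-colouring, which is a contradiction.

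\smallskip\noindent\textbf{Case A: $\cO\ne\emptyset$.}
Fix $W\in\cO$ and a routing. Representatives that point to $W$ lie outside $\cT$. By Fact~\ref{fact:shift}, they have no neighbours in $Y$. So each $y\in Y$ has a legal swap in $W$, and we fix a chain from it. As $Y$ is independent, these chains use disjoint sets of vertices of $W$ by Lemma~\ref{lem:chain}(c). By \eqref{eq:D}, $x'$ has exactly one neighbour in $W$. Choose $y\in Y$ whose chain avoids that neighbour, and pass to the outcome of this chain.

The outcome is clean. Our routing remains valid, since every swap after the first is made at a tight vertex. The class $U$ is unchanged, so $x$ and $x'$ have no neighbours in $U$, and they stay in $X$ by Lemma~\ref{lem:swap}. The vertices of $Y-y$ are not tight, so they stay in $B$. By the choice of the chain, in the new graph $H_X$ each vertex of $Y-y$ has neighbourhood $\{x,x'\}$, and $x'$ has neighbourhood $Y-y$.

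Shift from $U$ and move $x$ into $U$. The shift does not involve $X$. Move $x'$ to $B$, and move two vertices of $Y-y$ to $X$. Now all $a$ classes are independent sets of size $m$. The remaining $bm$ vertices induce the disjoint union of $K_{1,2b-2}$ and a subgraph of the previous $G[B]$. This graph has Ore-degree at most $2b$ and contains no $b$-obstruction. So it has an equitable $b$-colouring, which completes an equitable $k$-colouring of~$G$.

\smallskip\noindent\textbf{Case B: $\cO=\emptyset$.}
Now $U=V_0$ and $k=b+t+1$, and each vertex of $Y$ has degree $2t+1$. Let $Z=\{z\colon N(z)=Y\}$.

We first show that every class of $\cT$ contains two vertices of $Z$. This holds for $X$. As $\cD[\cT]$ is strongly connected, it suffices to consider an arc $W'W$ in $\cD[\cT]$ such that $W$ contains distinct $z,z'\in Z$, and to show that $W'$ contains two vertices of $Z$. Let $v\in W'$ have no neighbour in $W$. Suppose that $v$ is not adjacent to some $y\in Y$. Move $v$ and $y$ to $W$, move $z$ to $U$, and move $z'$ to $W'$. As $y$ is removable, this gives an equitable $k$-colouring. So $Y\subseteq N(v)$. Since $d(v)\le2k-(2t+1)=2b+1$, we have $v\in Z$, and Lemma~\ref{lem:key}(b) applies to~$W'$.

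Let $Z_0$ consist of two vertices of $Z$ from each class of $\cT$, and let $G_0=G-Y-Z_0$. Then $|V(G_0)|=k(m-2)+1$. Each $y\in Y$ has exactly one neighbour $v_y$ in $G_0$, namely its neighbour in $U$. Let $M=\{v_y\colon y\in Y\}$. If $|M|=1$, then $G$ contains $K_{2t+1,2b+1}$, which is a $k$-obstruction. So $|M|\ge2$.

\begin{claim}\label{claim:G0}
The graph $G_0$ has an equitable $k$-colouring whose unique class of size $m-1$ does not contain all of~$M$.
\end{claim}

\begin{proofclaim}
Suppose first that $d_{G_0}(v)\ge k$ for some $v\in M$. Colour $G_0$ equitably, using the minimality of $m$. We may assume that the largest class contains $M$. Since $d(v)\le2k-3$, some other class $Q$ contains at most one neighbour of $v$. Move $v$ to $Q$. If $v$ has a neighbour $q\in Q$, then $d(q)<k$, so we can move $q$ to a class other than $Q$. The result is equitable, and $v$ is separated from the rest of~$M$.

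Now suppose that $d_{G_0}(v)\le k-1$ for all $v\in M$. For distinct $v,v'\in M$, the graph $G_0+vv'$ has Ore-degree at most $2k$. If it contains no $k$-obstruction, then any equitable $k$-colouring of it is as required. So suppose that it contains one, say $K$. Then $vv'\in E(K)$, so $v$ and $v'$ have degree $k$ in $K$, and $K$ is $K_{k+1}$ or $K_{k,k}$. As $\theta(G)\le2k$, every vertex of $K$ has degree $k$ in $G$. So $K-vv'$ is a component of $G_0$, and exactly two edges join it to $Y$. Since $|Y|\ge3$, there is a vertex $v''\in M$ outside $K$. The edge $vv''$ is a bridge of $G_0+vv''$, so it lies in no $K_{k+1}$ or $K_{k,k}$. Hence we may use $v''$ in place of~$v'$.
\end{proofclaim}

Take the colouring from Claim~\ref{claim:G0}. We need to add one vertex to its largest class and two to each of the other $b+t$ classes. Each $y\in Y$ may join any class except that of $v_y$, which we say is \emph{forbidden} to $y$. Among the $b+t\ge b+1$ smaller classes, choose $b$ that are forbidden least often. Each chosen class is forbidden to at most $b$ vertices of~$Y$.

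Add a vertex $y_0\in Y$ to the largest class, where that class is not forbidden to $y_0$. If $b=1$ and the chosen class is forbidden to some vertex, take that vertex as $y_0$. The $2b$ vertices of $Y-y_0$ can now be placed two to each chosen class. For $b=1$ this is clear, and for $b\ge2$ it follows from Hall's theorem, since $b\le2b-2$. Finally, add the $2t$ vertices of $Z_0$ in pairs to the remaining $t$ classes. This is an equitable $k$-colouring of $G$, and the proof of Theorem~\ref{thm:all}, and hence of Theorem~\ref{thm:main}, is complete.
\end{proof}

We close with two limitations of the method. First, the core is defined through all clean equivalent states, and our proof does not give a polynomial-time algorithm as it stands. Second, the proof does not apply to the list version of Conjecture~\ref{conj:CLW} proposed by Kostochka, Pelsmajer, and West~\cite{KPW}. The lower bound in Lemma~\ref{lem:count} uses that every vertex of $B$ has a neighbour in the single class $X$. With lists, this is guaranteed only for vertices whose list contains the colour of $X$, and the lists on $B$ may largely avoid the terminal classes. It appears that one would have to count edges at non-terminal classes too.

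\end{document}
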